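\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}

\title[Contractible closed geodesics and the universal cover]{Contractible closed geodesics\\ and the universal cover}
\author{Claude}
\date{Autonomous unpublished manuscript}


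\begin{abstract}
We prove that a closed Riemannian manifold has infinitely many contractible closed geodesics whenever the rational cohomology algebra of its universal cover needs more than one generator. This extends the theorem of Gromoll--Meyer and Vigu\'e-Poirrier--Sullivan to arbitrary fundamental groups.

\tableofcontents
\end{abstract}

\maketitle

\section{Introduction}\label{s:introduction}

The purpose of this paper is to remove the hypothesis on the fundamental group from the classical multiplicity theorem for closed geodesics. By a closed geodesic of a closed connected Riemannian manifold $(M,g)$ we mean a non-constant geodesic $\gamma:\R/\Z\to M$, not necessarily prime. We always count closed geodesics by their images, so that a geodesic and all its iterates count as one.

It is an old conjecture that there are infinitely many closed geodesics as soon as $\dim M\geq2$. Gromoll and Meyer \cite{GM} proved this for simply connected manifolds whose free loop space has unbounded Betti numbers. Vigu\'e-Poirrier and Sullivan \cite{VS} then showed that the rational Betti numbers are unbounded exactly when the algebra $H^*(M;\Q)$ is not generated by one element. If the fundamental group is finite, these results can be applied to the universal cover, and the closed geodesics they produce are contractible. The spheres and the other compact rank one symmetric spaces, which escape this criterion, are the subject of the recent preprints \cite{OAI,CDZ}.

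If the fundamental group is infinite, the universal cover is not compact and the argument breaks down. Most known results look instead for non-contractible geodesics, and impose conditions on the group \cite{BH,Tai,RT} or on the metric \cite{BTZ,CM}. Shelukhin and Zhang \cite{SZ} treat every metric when $\pi_1(M)$ has infinitely many conjugacy classes and fixes a higher homotopy class with non-zero Hurewicz image. They point to the algebra of the group ring as an obstacle to going further. Indeed, the homology of the space of contractible loops of $M$ sees that of the loop space of the universal cover only through the homology of $\pi_1(M)$, and a large module may have no group homology at all. Infinitely many contractible closed geodesics were found by Gromov when the word problem is unsolvable \cite{Gro,Nab}, and by Paternain and Petean for bumpy metrics on certain connected sums \cite{PP}. Our main result requires nothing of the group, of its action on the homotopy groups, or of the metric.

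\begin{thm}\label{t:GM}
Let $(M,g)$ be a closed connected Riemannian manifold. If the rational cohomology algebra of its universal cover is not generated by one element, then $(M,g)$ has infinitely many contractible closed geodesics.
\end{thm}

We will deduce this from Theorem~\ref{t:main}, which gives the same conclusion when the homology of the universal cover is infinite dimensional over some field. That case has two further consequences. The first one involves the fundamental group alone.

\begin{cor}\label{c:group}
Let $G$ be the fundamental group of a closed connected Riemannian manifold with only finitely many contractible closed geodesics. Then $H^*(G;\F G)$ has total dimension one for every field $\F$.
\end{cor}

This is the cohomological condition that singles out Poincar\'e duality groups. It fails for the groups with infinitely many ends, and for $\mathrm{SL}_k(\Z)$ with $k\geq2$ by \cite{BS}. Lange and Zwickler \cite{LZ} obtained a duality statement of this kind for orbifolds without any closed geodesic. The second consequence settles the closed geodesics conjecture for two classes of manifolds.

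\begin{cor}\label{c:conjecture}
Let $M$ be a closed connected manifold with infinite fundamental group. Every Riemannian metric on $M$ has infinitely many closed geodesics if
\begin{itemize}
\item[(i)] $M$ is a connected sum of two manifolds of dimension at least three, neither of which is a homotopy sphere, or
\item[(ii)] $M$ has dimension four and is not aspherical.
\end{itemize}
\end{cor}

Rademacher and Taimanov \cite{RT} proved (i) when neither summand is simply connected, and when one summand has positive first Betti number. They also explain the case of a finite fundamental group. We do not settle the conjecture in general: Theorem~\ref{t:GM} leaves out the universal covers with the rational cohomology of a point or of a sphere, or with a truncated polynomial algebra as rational cohomology. In particular it says nothing about aspherical manifolds.

The proof rests on the main lemma of Macarini and Mazzucchelli \cite{MM}, by which a high iterate of a closed geodesic cannot be a mountain pass of a fixed dimension $d$. If there are only finitely many contractible closed geodesics, it follows that all $d$-dimensional families of contractible loops can be shortened to one and the same length. Lemma~\ref{l:main} shows that this is impossible when the universal cover has infinite dimensional homology. The lemma of \cite{MM} is proved by moving the pieces of an iterated loop one after the other, a device due to Bangert \cite{Ban,BK}. We also use a cohomological form of this device, Lemma~\ref{l:product}, which disposes of the rationally hyperbolic universal covers. For the rationally elliptic ones we reduce to an argument of Jones and McCleary \cite{JM}.

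\subsection{Organization of the paper}
Section~\ref{s:preliminaries} quotes the results on iterated closed geodesics that we need, and draws from them finiteness properties of the loop space. Section~\ref{s:products} contains the lemma on products of cohomology classes. Universal covers with infinite dimensional homology are treated in Section~\ref{s:main_lemma}, and the remaining ones in Section~\ref{s:finite}. The results stated above are proved in Section~\ref{s:multiplicity}.

\section{Preliminaries}\label{s:preliminaries}

\subsection{The space of contractible loops}
Throughout the paper, $(M,g)$ is a closed connected Riemannian manifold of dimension $n$, with fundamental group $G$ and universal cover $X$. On the Hilbert manifold $W^{1,2}(\R/\Z;M)$ we consider the energy
\[
E(\zeta)=\int_0^1 g(\dot\zeta(t),\dot\zeta(t))\,\mathrm{d}t .
\]
It satisfies the Palais--Smale condition, and its non-constant critical points are the closed geodesics. We write $\orb(\gamma)$ for the circle of time translates of a closed geodesic $\gamma$, $\ind(\gamma)$ for its Morse index, and $\gamma^m$ for its $m$-th iterate. Spaces of $W^{1,2}$ loops and of continuous loops are homotopy equivalent, and we pass from one to the other without comment.

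Let $\Lambda$ be the connected component of the contractible loops. For a regular value $b>0$, the set $\Lambda\cap\{E<b\}$ has the homotopy type of a finite complex. The map $\ev:\Lambda\to M$, $\ev(\zeta)=\zeta(0)$, is a fiber bundle with a section given by the constant loops. Its fiber is the based loop space $\Omega X$, and its monodromy is induced by the deck transformations. We regard a $G$-module $N$ as a local system on $M$ and, through $\ev$, on $\Lambda$.

We will study the consequences of the following assumption:
\begin{equation}\label{e:finite}\tag{$*$}
\text{$(M,g)$ has only finitely many contractible closed geodesics.}
\end{equation}
Under \eqref{e:finite}, the critical circles in $\Lambda$ come from the iterates of finitely many prime closed geodesics $\gamma_1,\dots,\gamma_s$, each of which has a contractible iterate. Only finitely many of these circles lie below any given level, so they are isolated in the critical set. The non-contractible circles $\orb(\gamma_i^m)$ are isolated as well. Otherwise, after iterating, we would obtain critical circles accumulating on a contractible one.

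\subsection{Iterated closed geodesics}
In the next two statements, $\gamma$ is a prime closed geodesic such that $\orb(\gamma^m)$ is an isolated critical circle for every $m\geq1$. The first is \cite[Lemma~4.1]{MM}, applied to the identity isometry.

\begin{lem}[Macarini--Mazzucchelli]\label{l:MM}
Let $d\geq1$. If $m$ is large enough, $c=E(\gamma^m)$, and $V$ is a small enough neighborhood of $\orb(\gamma^m)$, then the following is true. Every continuous map $u:K\to\{E<c\}\cup V$ on a compact domain $K\subset\R^d$ with $u(\partial K)\cap V=\varnothing$ can be deformed into $\{E<c\}$ by a homotopy in the free loop space that is stationary outside $u^{-1}(V)$. \hfill\qed
\end{lem}

The second collects the iteration theory of \cite{GM}.

\begin{lem}[Gromoll--Meyer]\label{l:GM}
Let $\F$ be a field.
\begin{itemize}
\item[(i)] Either $\ind(\gamma^m)=0$ for all $m$, or there are $\epsilon,a>0$ such that $\ind(\gamma^{m+l})\geq\ind(\gamma^m)+\epsilon l-a$ for all $m,l\geq1$.
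\item[(ii)] Restrict $E$ to a slice normal to $\orb(\gamma^m)$ at $\gamma^m$. The local homology of this restriction at $\gamma^m$, with coefficients in $\F$, lies in the degrees from $\ind(\gamma^m)$ to $\ind(\gamma^m)+2n-2$. Its dimension is bounded independently of $m$. \hfill\qed
\end{itemize}
\end{lem}

\begin{lem}\label{l:connected}
Assume \eqref{e:finite}. For every $d\geq1$ there is a regular value $b>0$ such that the inclusion $\Lambda\cap\{E<b\}\hookrightarrow\Lambda$ is $d$-connected. In particular, every map to $\Lambda$ from a finite complex of dimension at most $d$ is homotopic to a family of loops of length less than $\sqrt b$.
\end{lem}

\begin{proof}
Choose a regular value $b$ of $E|_\Lambda$ so large that Lemma~\ref{l:MM} holds, in each of the dimensions $1,\dots,d$, for all iterates of $\gamma_1,\dots,\gamma_s$ of energy above $b$. Let $u:B^i\to\Lambda$ be a map from a closed ball of dimension $1\leq i\leq d$, with $u(\partial B^i)\subset\{E<b\}$. Let $c$ be the infimum of $\max E\circ u'$ over the maps $u'$ homotopic to $u$ relative to $\partial B^i$. We must show that $c<b$.

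Suppose $c\geq b$. Then $c$ is a critical value, and so $c>b$. Choose neighborhoods $V_l$ of the finitely many critical circles at level $c$ as in Lemma~\ref{l:MM}, with pairwise disjoint closures contained in $\{E>b\}$. By the deformation lemma we can assume that $u$ takes values in $\{E<c\}\cup\bigcup_lV_l$. Choose pairwise disjoint compact domains $K_l$ in the interior of $B^i$, with $u^{-1}(\overline{V_l})$ contained in the interior of $K_l$. Applying Lemma~\ref{l:MM} to each restriction $u|_{K_l}$, we deform $u$ into $\{E<c\}$ relative to $\partial B^i$. This is incompatible with the definition of $c$.
\end{proof}

\begin{lem}\label{l:finiteness}
Assume \eqref{e:finite}.
\begin{itemize}
\item[(i)] Each functor $N\mapsto H^i(\Lambda;N)$ commutes with filtered colimits of $G$-modules.
\item[(ii)] For every field $\F$ there is a constant $C$ such that $\dim H^i(\Lambda;N)\leq C\dim N$ for all degrees $i$ and all finite dimensional $\F G$-modules $N$.
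\end{itemize}
\end{lem}

\begin{proof}
By Lemma~\ref{l:connected}, in any bounded range of degrees the cohomology of $\Lambda$ with local coefficients is that of a finite complex. This proves (i), and also (ii) for $i\leq2n$.

For $i>2n$ we argue as in \cite{GM}. By duality it is enough to bound homology. A tubular neighborhood of a critical circle $\orb(\gamma^m)$ is a bundle of slices over the circle, compatibly with $E$, and $N$ is constant on each slice. By the Wang sequence and Lemma~\ref{l:GM}(ii), the local homology of the circle with coefficients in $N$ has dimension at most $C'\dim N$, with $C'$ independent of the circle and of $N$. It lies in the degrees from $\ind(\gamma^m)$ to $\ind(\gamma^m)+2n-1$. The constant loops and the circles of index zero do not contribute to degree $i$. By Lemma~\ref{l:GM}(i), the number of circles that do contribute is bounded independently of $i$. The Morse inequalities now give the claim.
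\end{proof}

\section{Products of cohomology classes}\label{s:products}

\subsection{Coefficients in a complex}
Fix a field $\F$. By a complex on a space $Z$ we mean an object $\cC$ of the bounded derived category of sheaves of $\F$-vector spaces, and $H^*(Z;\cC)$ denotes its hypercohomology. Thus a class of degree $i$ is a morphism $\F[-i]\to\cC$. The tensor product of morphisms defines the product
\[
\theta_1\cdots\theta_m\in H^*(Z;\cC^{\otimes m})
\]
of homogeneous classes $\theta_1,\dots,\theta_m\in H^*(Z;\cC)$. Our spaces will be open subsets of finite complexes or of Hilbert manifolds, so that for local systems we recover singular cohomology and its cup product.

\subsection{One factor at a time}
In Bangert's homotopy the $m$ pieces of an iterated loop are moved at different moments. Hence the number of pieces in motion at any one moment is bounded independently of $m$. The next lemma does the same with the $m$ factors of a product. The covering in its proof is that of Kolmogorov and Ostrand \cite{Ost}.

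\begin{lem}\label{l:product}
Let $\pi:Z\to M$ be a continuous map, let $\cB\to\cC\to\cD\to\cB[1]$ be a distinguished triangle of complexes on $Z$, and let $m>n$. There is a morphism of complexes $\cG\to\cC^{\otimes m}$ with the following properties.
\begin{itemize}
\item[(i)] $\cG$ is an iterated extension of the complexes $\cB^{\otimes(m-i)}\otimes\cD^{\otimes i}$ with $0\leq i\leq n$, each occurring $\binom mi$ times.
\item[(ii)] Let $\theta_1,\dots,\theta_m\in H^*(Z;\cC)$. Suppose that every point of $M$ has an open neighborhood $U$ such that all the $\theta_i$ map to zero in $H^*(\pi^{-1}(U);\cD)$. Then $\theta_1\cdots\theta_m$ lies in the image of $H^*(Z;\cG)$.
\end{itemize}
\end{lem}

\begin{proof}
Represent the triangle by a termwise split exact sequence $0\to\cB\to\cC\to\cD\to0$ of bounded below complexes of injective sheaves. For $S\subset\{1,\dots,m\}$, let $\cC_S\subset\cC^{\otimes m}$ be the tensor product with $\cC$ in the positions belonging to $S$, and $\cB$ in the others. Let $\cG$ be the sum of the $\cC_S$ with $|S|\leq n$. Filtering by $|S|$ gives (i).

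For (ii), take a smooth triangulation of $M$ each of whose closed simplexes lies in one of the neighborhoods $U$. Perturb it by $m$ generic diffeomorphisms close to the identity. By transversality, any $n+1$ of the resulting $(n-1)$-skeleta have empty intersection. Let $U_i$ be the union of the open $n$-simplexes of the $i$-th triangulation. Then every point of $M$ lies in all but at most $n$ of the sets $U_1,\dots,U_m$.

Represent $\theta_i$ by a global cocycle $c_i$ of $\cC$. Since $U_i$ is a disjoint union of open sets over which the image of $\theta_i$ vanishes, the image of $c_i$ in $\cD$ is a coboundary $\mathrm{d}\beta_i$ on $\pi^{-1}(U_i)$. Injective sheaves are flabby, so $\beta_i$ extends to $Z$, and the extension lifts to $\cC$. After subtracting the coboundary of this lift, $c_i$ is a section of $\cB$ on $\pi^{-1}(U_i)$. The germ of $c_1\otimes\dots\otimes c_m$ at any point $z\in Z$ now belongs to $\cC_S$, where $S=\{i\mid\pi(z)\notin U_i\}$ has at most $n$ elements. Hence $c_1\otimes\dots\otimes c_m$ is a global cocycle of $\cG$, and its class maps to $\theta_1\cdots\theta_m$.
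\end{proof}

When $\cB=0$ we get $\cG=0$, and the lemma reduces to the vanishing of long products familiar from Lusternik--Schnirelmann theory.

\section{The main lemma}\label{s:main_lemma}

\subsection{Statement and outline of the proof}
The following lemma does not assume \eqref{e:finite}. It provides minimax values that tend to infinity while the dimension of the families stays bounded.

\begin{lem}\label{l:main}
Assume that $H_*(X;\F)$ is infinite dimensional for some field $\F$, and let $q+1$ be the first degree in which it is so. For every $L>0$ there is a map to $\Lambda$, from a finite complex of dimension at most $q(n+1)$, that is not homotopic to any family of loops of length less than $L$.
\end{lem}

We will take a $q$-dimensional family of based loops that sweeps out very many homology classes of $X$, and concatenate $n+1$ independent copies of it. Suppose that the result can be shortened. Short loops with nearby base points stay in a ball, and a ball carries at most $w$ independent classes, where $w$ depends only on $L$. So, once $w$ generic cohomology classes have been killed by a change of coefficients, all the others vanish locally over $M$, and their $(n+1)$-fold products vanish globally. On the other hand, killing $w$ classes destroys too little of the cohomology of the original family for this to happen. The statement was suggested by Kropholler's theorem \cite{Kro} that soluble groups of type $\mathrm{FP}_\infty$ have finite rank, although the proof is different.

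\subsection{Classes swept out by a family of loops}
Extending scalars, we may assume that $\F$ is infinite, and we omit it from the notation. Since $X$ is simply connected, $q\geq1$.

A family of loops in $X$ parametrized by $Z$ is a map $h:Z\times S^1\to X$. The slant product with the fundamental class of the circle defines a linear map
\[
h^\flat:H^{q+1}(X)\to H^q(Z),\qquad h^\flat a=h^*a/[S^1].
\]
It depends only on the homotopy class of $h$. If the loops parametrized by $Z'\subset Z$ lie in a subset of $X$ on which $a$ vanishes, then $h^\flat a$ vanishes on $Z'$.

\begin{lem}\label{l:sweep}
For every $r$ there are a connected finite complex $Y$ of dimension at most $q$ and a map $f:Y\to\Omega X$ such that $f^\flat$ has rank at least $r$.
\end{lem}

\begin{proof}
Consider the homology spectral sequence of the path fibration of $X$. Since $H_i(X)$ is finite dimensional for $i\leq q$, so is $H_i(\Omega X)$ for $i<q$. Therefore the differentials $d^2,\dots,d^q$ starting from $H_{q+1}(X)$ have finite dimensional targets, and the transgressive classes have finite codimension in $H_{q+1}(X)$. These classes form the image of the homology suspension $\sigma:H_q(\Omega X)\to H_{q+1}(X)$, which thus has infinite rank. Choose $r$ classes with independent images under $\sigma$. Let $Y$ be a connected finite subcomplex of the $q$-skeleton of a CW model of $\Omega X$ that carries them. Up to sign, $f^\flat$ is the transpose of $\sigma\circ f_*$.
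\end{proof}

\subsection{Families of concatenated loops}

\begin{proof}[Proof of Lemma~\ref{l:main}]
Since $M$ is compact, every ball of radius $L+1$ in $X$ lies in a deck translate of one fixed compact polyhedron. Hence there is an integer $w\geq1$ such that the map $H_{q+1}(B)\to H_{q+1}(X)$ has rank at most $w$ for every such ball $B$. Apply Lemma~\ref{l:sweep} with
\begin{equation}\label{e:r}
r=(w+1)^{n+1}+n+1.
\end{equation}
Set $Z=Y^{n+1}$, with projections $\pr_0,\dots,\pr_n$. Let $h$ be the family that assigns to $(y_0,\dots,y_n)$ the concatenation of the loops $f(y_0),\dots,f(y_n)$. Then
\begin{equation}\label{e:additive}
h^\flat a=\sum_{l=0}^n\pr_l^*f^\flat a,\qquad\forall a\in H^{q+1}(X).
\end{equation}
We claim that the projection of $h$ to $M$ is the required family. If not, we can lift the shortening homotopy, and obtain a family $h'$ in $X$ that is homotopic to $h$ and consists of loops of length less than $L$.

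Let $\pi:Z\to M$ send $z$ to the projection of $h'(z,0)$. Cover $M$ by finitely many convex open balls $U$ of diameter less than $1$. Each $\pi^{-1}(U)$ splits into finitely many disjoint open sets, according to the sheet over $U$ that contains $h'(z,0)$. Call all these sets $Z_\nu$. The loops of $h'$ parametrized by $Z_\nu$ lie in a ball $B_\nu$ of radius $L+1$. Let $W_\nu\subset H_{q+1}(X)$ be the image of $H_{q+1}(B_\nu)$, so that $\dim W_\nu\leq w$.

Consider $w$-tuples of linear forms on the finite dimensional space $\sum_\nu W_\nu$. Those whose restrictions span the dual of a given $W_\nu$ form a non-empty Zariski open set. As $\F$ is infinite, these finitely many sets have a common point. So there are $a_1,\dots,a_w\in H^{q+1}(X)$ that span the dual of every $W_\nu$. Any $a\in H^{q+1}(X)$ agrees on $B_\nu$ with a linear combination of the $a_j$. Since $h^\flat=(h')^\flat$, we obtain
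\begin{equation}\label{e:local_span}
h^\flat a|_{Z_\nu}\in\mathrm{span}\big\{h^\flat a_1|_{Z_\nu},\dots,h^\flat a_w|_{Z_\nu}\big\},\qquad\forall a,\ \forall\nu.
\end{equation}

The classes $f^\flat a_1,\dots,f^\flat a_w$ define a morphism $\F^w[-q]\to\F$ of complexes on $Y$. Complete it to a distinguished triangle
\[
\F^w[-q]\longrightarrow\F\overset{\kappa}{\longrightarrow}\cK\longrightarrow\F^w[1-q].
\]
On $Z$, set $\cC=\bigotimes_l\pr_l^*\cK$ and $\phi=\bigotimes_l\pr_l^*\kappa:\F\to\cC$. The morphism $\phi$ factors through each $\pr_l^*\kappa$. It therefore annihilates the classes $\pr_l^*f^\flat a_j$ and, by \eqref{e:additive}, the classes $h^\flat a_j$. By \eqref{e:local_span}, every class $\phi_*h^\flat a\in H^q(Z;\cC)$ vanishes on each $Z_\nu$, and thus on each $\pi^{-1}(U)$. Lemma~\ref{l:product}, with $\cB=0$ and $m=n+1$, gives
\begin{equation}\label{e:vanishing}
(\phi_*h^\flat b_0)\cdots(\phi_*h^\flat b_n)=0,\qquad\forall b_0,\dots,b_n\in H^{q+1}(X).
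\end{equation}

We now compute this product directly. Let $\psi:H^*(Y)\to H^*(Y;\cK^{\otimes(n+1)})$ be induced by $\kappa^{\otimes(n+1)}$. By the K\"unneth formula,
\[
H^*(Z;\cC^{\otimes(n+1)})\cong H^*(Y;\cK^{\otimes(n+1)})^{\otimes(n+1)},
\]
and the product in \eqref{e:vanishing} is the image under $\psi^{\otimes(n+1)}$ of the cup product of the $h^\flat b_i$. Put $t_i=f^\flat b_i$. Products of two of the $t_i$ vanish because $\dim Y\leq q$. By \eqref{e:additive}, equation \eqref{e:vanishing} becomes
\[
\sum_{\rho}\pm\,\psi(t_{\rho(0)})\otimes\dots\otimes\psi(t_{\rho(n)})=0,
\]
where $\rho$ ranges over the permutations of $\{0,\dots,n\}$. This forces $\psi(t_0),\dots,\psi(t_n)$ to be linearly dependent. As the $b_i$ were arbitrary, $\psi\circ f^\flat$ has rank at most $n$.

It remains to bound the kernel of $\psi$ in degree $q$. This kernel is a quotient of $H^{q-1}(Y;\cQ)$, where $\cQ$ is the cone of $\kappa^{\otimes(n+1)}$. The complex $\cQ$ is an iterated extension of $(w+1)^{n+1}-1$ complexes of the form $\F[i(1-q)]$ with $i\geq1$. For each of them,
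\[
H^{q-1}(Y;\F[i(1-q)])=H^{(1-i)(q-1)}(Y)
\]
has dimension at most one, since the degree is not positive and $Y$ is connected. So the kernel has dimension less than $(w+1)^{n+1}$. By \eqref{e:r}, the rank of $\psi\circ f^\flat$ exceeds $n$, a contradiction.
\end{proof}

\section{Universal covers with finite Betti numbers}\label{s:finite}

In this section we assume that $H_*(X;\Q)$ is finite dimensional. Recall that $X$ is called rationally elliptic if $\pi_*(X)\otimes\Q$ is finite dimensional too, and rationally hyperbolic otherwise.

\subsection{The rationally hyperbolic case}
Here all coefficients are rational. We set
\[
r_j=\dim\pi_j(\Omega X)\otimes\Q,\qquad h_j=\sum_{0<i<j}\dim H^i(\Omega X),
\]
and we let $\Gamma_j$ be the image of $\Q G$ in $\mathrm{End}(H^j(\Omega X))$, seen as a left $G$-module.

\begin{lem}\label{l:sizes}
There are constants $B>1$ and $c$ such that $h_j\leq B^j$ and $\dim\Gamma_j\leq(j+1)^c$ for all $j$.
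\end{lem}

\begin{proof}
The enveloping algebra of the minimal Lie model of $X$ is a differential tensor algebra $TW$, where $W$ is finite dimensional and positively graded. Its homology is $H_*(\Omega X)$, and every self-map of $X$ acts on this homology through an endomorphism of the differential algebra $TW$; see \cite[Part~IV]{FHT01}. The first bound follows by counting words. An endomorphism of $TW$ is determined by a degree preserving linear map $W\to TW$, and these maps form a vector space of some finite dimension $c$. The induced operator on $(TW)_j$ is a polynomial function, of degree at most $j$, on this vector space. Hence all such operators span a space of dimension at most $(j+1)^c$.
\end{proof}

\begin{lem}\label{l:hyperbolic}
If \eqref{e:finite} holds, then $X$ is rationally elliptic.
\end{lem}

\begin{proof}
Let $C$ be the constant of Lemma~\ref{l:finiteness}(ii) for $\F=\Q$. We will prove that
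\begin{equation}\label{e:inequality}
\binom{r_j}{m}\leq C\,(\dim\Gamma_j)^m\,(1+mh_j)^n,\qquad\forall j\geq2,\ m>n.
\end{equation}
This suffices. Indeed, if $X$ is rationally hyperbolic, a theorem of F\'elix, Halperin and Thomas \cite{FHT82} gives $A>1$ such that $r_j\geq A^j$ for infinitely many $j$. Fix $m>n$ with $A^m>B^n$. By Lemma~\ref{l:sizes}, inequality \eqref{e:inequality} fails when such a $j$ is large.

Fix $j$ and $m$, and write $r=r_j$ and $\Gamma=\Gamma_j$. The cohomology sheaves $\cH^i$ of the direct image $R\ev_*\Q$ are the local systems on $M$ with stalks $H^i(\Omega X)$. The section of $\ev$ gives a splitting $R\ev_*\Q=\Q\oplus\cT$, where $\cT$ has cohomology in positive degrees only. Put $\cV=\tau_{\leq j-1}\cT$. The adjunction morphism $\ev^*R\ev_*\Q\to\Q$ induces the middle vertical arrow and the morphism $\alpha$ in the following diagram, which we complete to a morphism of distinguished triangles on $\Lambda$:
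\[
\begin{array}{ccccccc}
\ev^*\cV&\longrightarrow&\ev^*\tau_{\leq j}\cT&\longrightarrow&\ev^*\cH^j[-j]&\longrightarrow&\ev^*\cV[1]\\[2pt]
\big\|&&\big\downarrow&&\big\downarrow{\scriptstyle\theta}&&\big\|\\[2pt]
\ev^*\cV&\overset{\alpha}{\longrightarrow}&\Q&\overset{\phi}{\longrightarrow}&\cC&\longrightarrow&\cD.
\end{array}
\]
For $v\in H^j(\Omega X)$, the map $a\mapsto av$ is a morphism of local systems $\Gamma\to\cH^j$. Composing it with $\theta$, we obtain a class
\[
\theta_v\in H^j(\Lambda;\cC\otimes\Gamma^*).
\]
These classes have two properties. First, the connecting morphism $\cH^j[-j]\to\cV[1]$ vanishes on every contractible open set $U\subset M$, since local systems on $U$ have no higher cohomology. By the right square, the image of $\theta_v$ in the cohomology of $\cD\otimes\Gamma^*$ vanishes on $\ev^{-1}(U)$. Second, restrict $\theta_v$ to the fiber $\Omega X$ and evaluate it at $1\in\Gamma$. By the middle square, the result is $\phi_*v\in H^j(\Omega X;\cC)$.

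We apply Lemma~\ref{l:product} to the map $\ev$ and the triangle $\Gamma^*\to\cC\otimes\Gamma^*\to\cD\otimes\Gamma^*$. By the first property, all $m$-fold products of classes $\theta_v$ come from $H^{mj}(\Lambda;\cG)$. The complex $\cG$ is an iterated extension of shifts of local systems pulled back from $M$, of total rank
\[
(\dim\Gamma)^m\sum_{i=0}^n\binom mi h_j^i\leq(\dim\Gamma)^m(1+mh_j)^n.
\]
By Lemma~\ref{l:finiteness}(ii), the dimension of the span of these products is at most the right hand side of \eqref{e:inequality}.

For the lower bound, let $Y$ be a wedge of $r$ spheres of dimension $j$, and let $f:Y\to\Omega X$ represent a basis of $\pi_j(\Omega X)\otimes\Q$. The rational Hurewicz map of a loop space is injective. So there are $v_1,\dots,v_r\in H^j(\Omega X)$ whose pullbacks form a basis of $H^j(Y)$. Let $h:Y^m\to\Omega X$ be given by concatenation. Then $h^*v_i=\sum_l\pr_l^*f^*v_i$, and the classes
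\[
h^*(v_{i_1}\cdots v_{i_m})=\sum_\rho\pm\, f^*v_{i_{\rho(1)}}\otimes\dots\otimes f^*v_{i_{\rho(m)}},\qquad i_1<\dots<i_m,
\]
are linearly independent. The morphism $h^*\alpha$ is given by cohomology classes of $Y^m$ of degrees strictly between $0$ and $j$, so it is zero. Hence $h^*\phi$ has a left inverse. Pull back $\theta_{v_{i_1}}\cdots\theta_{v_{i_m}}$ by $h$, and in each tensor factor apply this left inverse and the evaluation at $1\in\Gamma$. By the second property we obtain $h^*(v_{i_1}\cdots v_{i_m})$. Thus these $\binom rm$ products are linearly independent, and \eqref{e:inequality} follows.
\end{proof}

\subsection{The rationally elliptic case}
Here we work modulo a large prime. The group $H_*(X;\Z)$ need not be finitely generated, so we must first control its torsion. The finiteness criterion used in the next proof is in the spirit of \cite{Bro}.

\begin{lem}\label{l:torsion}
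If \eqref{e:finite} holds, there is an integer $\ell\geq1$ such that $H_*(X;\Z[1/\ell])$ is a finitely generated $\Z[1/\ell]$-module.
\end{lem}

\begin{proof}
We show by induction on $j$ that, for a suitable ring $R=\Z[1/\ell]$, the $R$-modules $H_i(\Omega X;R)$ with $i\leq j$ are free of finite rank. The case $j=n$ implies the lemma, by the spectral sequence of the path fibration. The case $j=0$ is trivial.

Assume the claim for $j-1$, and put $A=H_j(\Omega X;R)$. For an $RG$-module $N$, let $\cT_N$ be the derived direct image under $\ev$ of the local system $N$ on $\Lambda$. For $i\leq j$, its $i$-th cohomology sheaf is the local system $\Hom_R(H_i(\Omega X;R),N)$. Since $M$ is a finite complex, the inductive hypothesis shows that $H^*(M;\tau_{\leq j-1}\cT_N)$ commutes with filtered colimits in $N$. So does $H^*(M;\cT_N)=H^*(\Lambda;N)$, by Lemma~\ref{l:finiteness}(i). By the five lemma, so does
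\[
H^j(M;\tau_{\geq j}\cT_N)=\Hom_{RG}(A,N).
\]
This means that $A$ is a finitely presented $RG$-module.

Choose a basis of the finite dimensional space $A\otimes\Q$. Enlarge $\ell$ so that $R$ contains the coordinates of a finite set of generators of $A$, and the matrix entries of a finite symmetric set of generators of $G$. Then the quotient $A'$ of $A$ by its $R$-torsion is free of finite rank over $R$. As $G$ is finitely generated, the trivial module $R$ has a finite presentation over $RG$. Tensoring it with $A'$ gives a finite presentation of $A'$. Consequently the kernel of $A\to A'$ is finitely generated over $RG$, and so it is annihilated by a single positive integer. Inverting this integer completes the induction.
\end{proof}

\begin{lem}\label{l:elliptic}
If \eqref{e:finite} holds and $X$ is rationally elliptic, then the algebra $H^*(X;\Q)$ is generated by one element.
\end{lem}

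\begin{proof}
Suppose that it is not. By \cite{VS}, $\pi_{\mathrm{odd}}(X)\otimes\Q$ then has dimension at least two. By Lemma~\ref{l:torsion}, there is a map from a simply connected finite complex to $X$ that is a $p$-local equivalence for all large primes $p$. A theorem of McGibbon and Wilkerson \cite{MW} states that the loop space of a rationally elliptic finite complex is, at almost every prime, a finite product of spheres and loop spaces of spheres. Fix a large prime $p$. The Betti numbers of the algebra $H=H_*(\Omega X;\F_p)$ then grow at most polynomially. They are unbounded, because at least two of the factors are loop spaces of spheres.

F\'elix, Halperin and Thomas \cite{FHT91} proved that, if the mod $p$ loop space homology of a simply connected finite complex grows at most polynomially, then it is a finitely generated free module over a central polynomial subalgebra in finitely many variables; see also \cite[Section~4]{JM}. For $H$ there must be at least two variables. Squaring two of them, we find algebraically independent central elements $z_1,z_2\in H$ of even degree.

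Since $H$ is a finitely generated graded algebra over $\F_p$, the group $G$ acts on it through a finite quotient. Let $G'\subset G$ be a finite index subgroup that acts trivially and corresponds to an orientable cover $M'$. Let $\Lambda'$ be the space of contractible loops of $M'$. By Poincar\'e duality, the Serre spectral sequence of $\Lambda'\to M'$ takes the form
\[
E^2_{-s,t}=H^s(M';\F_p)\otimes H_t\ \Longrightarrow\ H_{t-s+n}(\Lambda';\F_p).
\]
It is a spectral sequence of algebras, with the cup and Pontryagin products on $E^2$. This is due to Cohen, Jones and Yan \cite{CJY}, and to Meier \cite{Mei} without the assumption of simple connectivity.

We conclude as in \cite[Lemma~2.3]{JM}. If a central element $z\in H$ of even degree survives to the page $E^k$, it is central there, and $d^k(z^p)=pz^{p-1}d^kz=0$. All differentials $d^k$ with $k>n$ vanish, and none ends in the column $s=0$. Therefore $E^\infty$ contains the polynomial algebra on $z_1^{p^n}$ and $z_2^{p^n}$. Hence the dimensions of
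\[
H^i(\Lambda';\F_p)=H^i(\Lambda;\F_p[G/G'])
\]
are unbounded, which contradicts Lemma~\ref{l:finiteness}(ii).
\end{proof}

\section{The multiplicity result}\label{s:multiplicity}

We can now describe the manifolds that satisfy \eqref{e:finite}. Point (iii) below is a version over a field of the multiplicativity of Poincar\'e duality in fibrations, for which see \cite{Kle}.

\begin{thm}\label{t:main}
Let $(M,g)$ be a closed connected Riemannian $n$-manifold with only finitely many contractible closed geodesics. Let $G$ be its fundamental group, $X$ its universal cover, and $\F$ any field. Then:
\begin{itemize}
\item[(i)] $H_*(X;\F)$ is finite dimensional;
\item[(ii)] the algebra $H^*(X;\Q)$ is generated by one element, possibly zero;
\item[(iii)] $H^*(G;\F G)$ has total dimension one and lies in degree $n-k$, where $k$ is the top degree of $H_*(X;\F)$.
\end{itemize}
\end{thm}

\begin{proof}
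If (i) failed, Lemma~\ref{l:main} would contradict Lemma~\ref{l:connected} with $d=q(n+1)$ and $L=\sqrt b$. Hence Section~\ref{s:finite} applies, and (ii) follows from Lemmas~\ref{l:hyperbolic} and~\ref{l:elliptic}.

For (iii), lift a triangulation of $M$ to $X$, and let $P$ be the resulting chain complex of finitely generated free $\F G$-modules. Let $G$ act diagonally on $\Hom_\F(P,\F G)$. The terms of this complex are coinduced modules, so its $G$-hypercohomology is computed by the invariants $\Hom_{\F G}(P,\F G)$. It therefore equals the compactly supported cohomology $H_c^*(X;\F)\cong H_{n-*}(X;\F)$. By (i), the cohomology of the complex $\Hom_\F(P,\F G)$ itself is the free module $H^*(X;\F)\otimes\F G$. A complex with free cohomology is quasi-isomorphic to its cohomology, and so
\[
H_{n-*}(X;\F)\cong H^*(G;\F G)\otimes H^*(X;\F).
\]
Comparing total dimensions, and then top degrees, we obtain (iii).
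\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:GM} and Corollary~\ref{c:group}]
These are points (ii) and (iii) of Theorem~\ref{t:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:conjecture}]
Suppose that some metric on $M$ has only finitely many closed geodesics. Then so do its lifts to the finite covers of $M$. None of these covers has fundamental group $\Z$, by the theorem of Bangert and Hingston \cite{BH}. None has first Betti number at least two, since shortest loops in pairwise non-proportional rational homology classes have distinct images.

The group $G$ is infinite, so for every field $\F$ its number of ends is $1+\dim H^1(G;\F G)$. By Theorem~\ref{t:main}(iii) this number is at most two. A group with two ends contains $\Z$ with finite index, which we have excluded. Therefore $G$ has one end, and $H^0(G;\F G)=H^1(G;\F G)=0$.

In case (i), write $M=M_1\# M_2$. Since $G=\pi_1(M_1)*\pi_1(M_2)$ has one end, one summand, say $M_2$, is simply connected. It is not a homotopy sphere, so $H_i(M_2;\F)\neq0$ for some field $\F$ and some $2\leq i\leq n-2$. The manifold $X$ is the connected sum of the universal cover of $M_1$ with infinitely many copies of $M_2$. Hence $H_i(X;\F)$ is infinite dimensional, contrary to Theorem~\ref{t:main}(i).

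In case (ii), $X$ is simply connected and not contractible, so for some field $\F$ the top degree of $H_*(X;\F)$ is at least two. By Theorem~\ref{t:main}(iii), $H^*(G;\F G)$ is one dimensional and lies in degree at most two, hence exactly two. Bowditch \cite{Bow} proved that a finitely presented group with $\dim H^2(G;\F G)=1$ has a finite index subgroup that is the fundamental group of a closed orientable surface of positive genus. The corresponding cover of $M$ has first Betti number at least two, which is again a contradiction.
\end{proof}

\end{document}
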